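# Contraction and Parallel Repetition for Two-Prover Games with Unbounded Answers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study how fast parallel repetition reduces the value of a two-prover game when the question distribution is fixed and the answers may be arbitrarily long. It has been open whether the decay is always exponential. We show that it is not. For an explicit distribution on 54 question pairs, the value after $n$ repetitions can be as large as $1/(4\sqrt n)$. Its question graph has treewidth three, whereas treewidth two is known to force exponential decay. For every $\varepsilon>0$, another fixed distribution allows values of order $n^{-\varepsilon}$. In the other direction, we prove that every two-prover question distribution forces decay at least as fast as a power of $1/\log n$. This replaces the bound that Verbitsky obtained from the density Hales–Jewett theorem. Our upper bound uses the splitting of a distribution into a uniform floor and a remainder, recently used for contraction analysis under privacy constraints. The floor hides local changes of a question, so the only obstruction to repetition comes from cycles of the question graph. The upper bound controls this obstruction, and the counterexamples realize it.

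## I. Introduction

In a two-prover game $G$, a verifier draws questions $(x,y)\sim P$, sends $x$ to Alice and $y$ to Bob, and applies a predicate to the questions and the two answers. The value $\operatorname{val}(G)$ is the largest acceptance probability that the provers can reach without communicating. In the repeated game $G^n$, they receive $n$ independent question pairs at once and must win all of them. Raz's theorem [2], in the form of [3], states that
$$\operatorname{val}(G^n)\le \exp\big(-\Omega\big((1-\operatorname{val}(G))^3\,n/s\big)\big),$$
where $s$ is the answer length. The bound gives no decay once $s$ is comparable to $n$. What the questions alone guarantee is measured by
$$\omega_P(n):=\sup\{\operatorname{val}(G^n):\ G\text{ has question distribution }P,\ \operatorname{val}(G)<1\}.$$

Verbitsky [4] proved that $\omega_P(n)\to0$. Whether the convergence is exponential for every $P$ is the basic question of the forbidden subgraph approach of Feige and Verbitsky [5]. Hązła, Holenstein and Rao [6] showed that it can fail with three provers, and that it holds for two-prover question graphs of treewidth at most two. The general two-prover case remained open.

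The difficulty lies in the zero entries of $P$, since full support implies exponential decay [7], [8]. Zero entries are also the obstacle to contraction analysis under local differential privacy. Grosse, Saeidian, Oechtering and Skoglund [1] handle them by considering distributions that are bounded below by a constant $c$, and writing
$$P=c\mu+d_c\bar P. \tag{1}$$
The floor $c\mu$ then produces contraction even for kernels with zeros.

In this work, we apply (1) on the support of a question distribution. The resulting contraction isolates one effect that the provers can exploit, namely winding around a cycle of the question graph. This effect appears in the following example. Take the cycle $\mathbb Z_{24}$ and add the three chords
$$\{0,12\},\qquad\{3,15\},\qquad\{7,19\}. \tag{2}$$
Bob receives a random edge of this graph, and Alice receives a random endpoint of that edge. We show that $\omega_P(n)\ge 1/(4\sqrt n)$ for this distribution.

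### A. Our Contributions

Section II collects definitions and related works. Section III derives a contraction estimate from (1). It implies that subgraph counts in the winning set of a strategy are nearly invariant under homotopy in the question graph.

In Section IV, we use this invariance to prove Theorem 1: if $P\ge c$ on its support $E$, then
$$\omega_P(n)\le 2(\log cn)^{-\kappa},$$
where $\kappa>0$ depends only on $|E|$.

Theorem 2 in Section V is our main result, and answers the open question in the negative. It gives the bound for (2) and, for each $\varepsilon>0$, a distribution on $O(1/\varepsilon)$ question pairs with
$$\omega_P(n)\ge n^{-\varepsilon}/250\qquad\text{for all }n.$$
Its proof can be read independently of Sections III and IV.

Section VI gives three applications. Slow decay occurs even for games of arbitrarily small value. The dependence on $s$ in Raz's theorem is necessary, up to a logarithm, for a single fixed question distribution. Finally, for fully supported distributions with floor $c$, the worst-case exponent is of order $c$.

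## II. Preliminaries

### A. Notation and Assumptions

All question and answer sets are finite, logarithms are natural, and $[k]=\{1,\dots,k\}$ with $[0]=\emptyset$. It suffices to consider deterministic strategies.

Let $P$ be a distribution on $\mathcal X\times\mathcal Y$ with support $E$. Its *question graph* $Q$ is the bipartite graph with edge set $E$, which we assume has no isolated vertices. The graph $Q^K$ has sides $\mathcal X^K,\mathcal Y^K$ and edge set $E^K$. Homomorphisms of bipartite graphs always preserve the two sides.

Following [1], the *$c$-interior* $\mathcal P_c(E)$ consists of the distributions on $E$ with $P(e)\ge c$ for all $e\in E$. These are the distributions of the form (1), where $\mu$ is the counting measure on $E$, $d_c=1-c|E|$, and $\bar P$ is arbitrary. Every distribution lies in the $c$-interior of its own support for some $c>0$.

### B. Games and Forbidden Subgraphs

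**Definition 1.** Let $F$ be a connected component of $Q$, and let $S\subseteq E^n$. A *copy of $F$ in $S$* is a homomorphism $\phi=(\phi_1,\dots,\phi_n):F\to Q^n$ that maps every edge into $S$, and for which some $\phi_i$ is the inclusion of $F$ in $Q$.

The following correspondence is due to Verbitsky [4] and Feige and Verbitsky [5]. We include the short proof in Appendix A.

**Lemma 1.**

1. If $\operatorname{val}(G)<1$, then for some component $F$, the winning set of any strategy for $G^n$ contains no copy of $F$.
2. If $Q$ is connected and $S\subseteq E^n$ contains no copy of $Q$, then some game with answer sets $[n]\times\mathcal X^n$ and $[n]\times\mathcal Y^n$ has $\operatorname{val}(G)<1$ and $\operatorname{val}(G^n)\ge P^n(S)$.

### C. Related Works

Exponential bounds on $\omega_P(n)$ are known for complete bipartite question graphs [7], [8] and for treewidth at most two [6]. To our knowledge, the only previous bound for arbitrary $P$ is that of [4]. It uses the density Hales–Jewett theorem on an alphabet of size $|E|$, for which [9] gives bounds of inverse-Ackermann type. The much stronger bounds of [10] concern alphabets of size three. Mittal [11] extends Lemma 1 to more provers and relates it to several extremal problems.

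Feige and Verbitsky [5] showed that the answer length cannot be removed from Raz's bound. Their question sets grow with the number of repetitions, so their examples do not decide the behavior of $\omega_P(n)$ for a fixed $P$. Bounds independent of the answer length are also known for special predicates, such as those of Feige and Kilian [12] and projection games [13].

Our proofs use several existing ideas besides (1). Revealing one prover's question to make the provers independent is due to Raz [2], and variance arguments of the kind used in Lemma 2 appear in [12]. The proof of Theorem 1 combines low-rank approximation [14] with recurrence in a compact set, as in the ergodic proof of Roth's theorem [15]. The link between single-vertex moves and homotopy is developed in [16]. Level sets of a sum are the classical examples of sets without combinatorial lines, and restricting digits is a standard way to avoid linear equations [17].

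## III. Contraction for Uniformly Bounded Question Distributions

Fix $P\in\mathcal P_c(E)$ and $S\subseteq E^n$. For a vertex $v$ of $Q$, let $E_v$ be the set of edges at $v$. Every edge lies in exactly two such stars, so we can cut the floor in (1) into stars:
$$P=\sum_v \frac{c|E_v|}{2}\,\mathrm{Unif}(E_v)+\sum_{e\in E}\big(P(e)-c\big)\,\mathrm{Unif}(\{e\}). \tag{3}$$
A *random cell* is one of the terms $E_v$ or $\{e\}$, drawn with its weight in (3). Every cell is a product set, and a uniform element of a random cell has law $P$.

**Definition 2.** Let $1\le K\le n$. A *frame* consists of uniformly random distinct positions $J_1,\dots,J_K\in[n]$ and independent random cells at the remaining positions. Write the product of these cells as $A\times B$, where $A\subseteq\mathcal X^{n-K}$ and $B\subseteq\mathcal Y^{n-K}$. For $\mathbf e\in E^K$, let $S_{\mathbf e}(a,b)\in\{0,1\}$ indicate whether $S$ contains the sequence that has $\mathbf e_k$ at position $J_k$ for all $k$, and $(a,b)\in A\times B$ elsewhere.

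The symbol $\mathbb E$ denotes expectation over the frame, while $\mathbb E_a$ and $\mathbb E_b$ denote uniform averages over $A$ and $B$. We set
$$\eta:=\big(c(n-K+1)\big)^{-1/2}.$$
The next lemma says that a question planted at a random position is hidden by the floor at the other positions. It is proved in Appendix B.

**Lemma 2 (Contraction).**

1. For every $\mathbf e\in E^K$, we have $|\mathbb E\,\mathbb E_{a,b}S_{\mathbf e}(a,b)-P^n(S)|\le K\eta$.
2. Let $\mathbf y,\mathbf y'\in\mathcal Y^K$ differ only in coordinate $k$. Let $\mathbf x^1,\dots,\mathbf x^s$ be common neighbors of $\mathbf y$ and $\mathbf y'$ in $Q^K$, all with the same $k$-th coordinate. Then
$$\Delta(a_1,\dots,a_s):=\mathbb E_b\prod_{u=1}^sS_{(\mathbf x^u,\mathbf y)}(a_u,b)-\mathbb E_b\prod_{u=1}^sS_{(\mathbf x^u,\mathbf y')}(a_u,b)$$
satisfies $\mathbb E\,\mathbb E_{a_1,\dots,a_s}\Delta^2\le\eta^2$. The same holds with the two sides exchanged.

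We apply the lemma to two kinds of objects. First, for a bipartite graph $H$ without isolated vertices and a homomorphism $\phi:H\to Q^K$, define
$$t(H,\phi):=\mathbb E_{(a_u),(b_v)}\prod_{(u,v)\in E(H)}S_{(\phi(u),\phi(v))}(a_u,b_v).$$

Second, regard $S_{\mathbf e}$ as the operator $L^2(B)\to L^2(A)$ given by $(S_{\mathbf e}f)(a)=\mathbb E_bS_{\mathbf e}(a,b)f(b)$. Its Hilbert–Schmidt norm, and hence its operator norm $\|S_{\mathbf e}\|$, is at most one. For a walk $p$ in $Q^K$, let $S_p$ be the left-to-right product of one factor per step. A step along $\mathbf e$ contributes $S_{\mathbf e}$ if it starts in $\mathcal X^K$, and $S_{\mathbf e}^*$ otherwise. Thus $S_{pp'}=S_pS_{p'}$, and the reversed walk $\bar p$ has $S_{\bar p}=S_p^*$.

Two walks in $Q$ with the same start are *homotopic* if they become equal after repeatedly deleting immediate backtracks. A *move* changes a homomorphism $H\to Q$ at a single vertex whose neighbors all have the same image, and produces another homomorphism. Walks are treated as homomorphisms from paths. The following elementary lemma is proved in Appendix C.

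**Lemma 3.**

1. Two homotopic walks of the same length $L$ are connected by at most $2L^2$ moves at interior vertices.
2. Let $T\subseteq Q$ be a tree containing the edge $e_0$. Every homomorphism $H\to T$ is connected to the homomorphism onto $e_0$ by at most $|V(H)||E|$ moves.

**Proposition 1 (Homotopy invariance).**

1. If two walks $p,p'$ of length $L$ in $Q^K$ are homotopic in every coordinate, then $\mathbb E\|S_p-S_{p'}\|\le2KL^2\eta$.
2. Suppose that every coordinate of $\phi:H\to Q^K$ maps into a tree $T\subseteq Q$ containing $e_0$. Let $\phi^0$ map all edges to $(e_0,\dots,e_0)$. Then $\mathbb E|t(H,\phi)-t(H,\phi^0)|\le K|V(H)||E|\eta$.

*Proof.* Apply Lemma 3 in one coordinate after another. It suffices to show that each move costs at most $\eta$ in expectation.

For a walk, a move changes the product of two consecutive factors by an operator whose kernel is the function $\Delta$ of Lemma 2, with $s=2$. The norm of this operator is at most $(\mathbb E_{a_1,a_2}\Delta^2)^{1/2}$, and all other factors have norm at most one.

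For $t(H,\phi)$, first average over the variable of the moved vertex. This average changes by $\Delta$, and all remaining factors lie in $[0,1]$.

In both cases, the claim follows from Lemma 2 and the Cauchy–Schwarz inequality. ∎

## IV. Parallel Repetition for Arbitrary Question Distributions

Proposition 1 does not control walks that go around a cycle of $Q$. We handle them by finding a set of coordinates in which going around simultaneously has almost no effect.

**Theorem 1.** Let $P\in\mathcal P_c(E)$. There is $\kappa>0$, depending only on $|E|$, such that whenever $cn>1$,
$$\omega_P(n)\le2(\log cn)^{-\kappa}.$$

*Proof.* Let $F$ be a component of $Q$ with $q$ edges, and let $S\subseteq E^n$ have $P^n(S)=2\delta>0$. We show that $S$ contains a copy of $F$ if
$$cn\ge\exp(\delta^{-C}), \tag{4}$$
where $C$ depends only on $|E|$. By Lemma 1, this proves the theorem with $\kappa=1/C$.

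*Step 1: Walks.* Fix a spanning tree $T$ of $F$ and an edge $e_0=(x_0,y_0)$ of $T$. Let $o$ be the closed walk $x_0y_0x_0$. Put $r=2q$ and $\rho=3r-1$.

For each edge $e=(x,y)$ of $F$, choose a walk $\alpha_e$ in $T$ from $x$ to $x_0$ of length $r$, and a walk $\beta_e$ in $T$ from $x_0$ to $y$ of length $r-1$. Such walks are obtained by padding tree paths with copies of $o$. Define
$$\gamma_e:=\bar\alpha_e\,e\,\bar\beta_e,\qquad p_{e,i}:=\alpha_e\,o^{2r+i}\beta_e\quad(i\ge0).$$
Then $\gamma_e$ is a closed walk of length $2r$ at $x_0$. The walk $p_{e,i}$ leads from $x$ to $y$ inside $T$ and has length $2(\rho+i)+1$.

For $I\subseteq[K]$ and a walk $p$ in $F$, let $p^I$ be the walk in $Q^K$ that follows $p$ in the coordinates of $I$ and moves back and forth along $e_0$ in the others. Given a frame, set
$$S_0:=S_{(e_0,\dots,e_0)},\qquad M:=S_0S_0^*,\qquad U_{e,k}:=S_{\gamma_e^{[k]}}\quad(0\le k\le K).$$

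For a tuple $\mathbf i=(i_e)_e$, let $H_{\mathbf i}$ be obtained from $F$ by replacing each edge $e$ with a path of length $2(\rho+i_e)+1$. Let $\phi_{\mathbf i}^I:H_{\mathbf i}\to Q^K$ map this path along $p_{e,i_e}^I$.

*Step 2: Parameters and choice of the frame.* Identify the edges of $F$ with $1,\dots,q$, and define
$$\tau=\delta^{q^2},\qquad D_e=\Big\lceil\big(8qD_1\cdots D_{e-1}/\tau\big)^{2\rho}\Big\rceil,\qquad D=D_1\cdots D_q,$$
$$\lambda=\frac{\tau}{64qD},\qquad \zeta=\lambda^22^{-qD},\qquad K=\Big\lceil(3/\lambda)^{q/\lambda^2}\Big\rceil.$$
Since $\delta\le1/2$, both $D$ and $1/\lambda$ are at most $\delta^{-O(1)}$, and both $K$ and $1/\zeta$ are at most $\exp(\delta^{-O(1)})$. Implicit constants depend only on $|E|$. In particular, (4) gives $K\le n/2$ when $C$ is large.

Let $Z$ be the sum of all the quantities
$$\|U_{e,k}U_{e,k}^*-M^{2r}\|,\qquad\|U_{e,k}^*U_{e,k}-M^{2r}\|, \tag{5}$$
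$$\big\|S_{\alpha_e^I}U_{e,k'}U_{e,k}^*M^iS_{\beta_e^I}-S_{e^I}(S_{e^I}^*S_{e^I})^{\rho+i}\big\|, \tag{6}$$
$$\big|t(H_{\mathbf i},\phi^I_{\mathbf i})-t(H_{\mathbf i},\phi^\emptyset_{\mathbf i})\big|. \tag{7}$$
Here $e$ ranges over the edges of $F$, and $0\le k\le K$ in (5). In (6) and (7), we take all $0\le k<k'\le K$ with $I=[k']\setminus[k]$, and all exponents $0\le i,i_e<\rho D$.

Proposition 1 applies to each term:

- In (5), both walks reduce to the empty walk in every coordinate.
- In (6), both walks reduce to $e$ in the coordinates of $I$, and to $e_0$ elsewhere.
- In (7), every coordinate maps into $T$.

Hence $\mathbb EZ\le(KD)^{O(1)}\eta$. For large $C$, condition (4) therefore gives $K\eta+\mathbb EZ/\zeta\le\delta$.

Let $\delta_0=\mathbb E_{a,b}S_0(a,b)$. By Lemma 2, $\mathbb E[\delta_0-Z/\zeta]\ge\delta$. As $\delta_0\le1$, we can fix a frame with
$$\delta_0\ge\delta\qquad\text{and}\qquad Z\le\zeta.$$

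*Step 3: Recurrence.* Let $\Pi$ be the spectral projection of $M$ onto the eigenvalues that are at least $\lambda$. Since $\operatorname{tr}M\le1$, its rank is at most $1/\lambda$. By (5),
$$\|(1-\Pi)U_{e,k}\|^2\le\lambda^{2r}+\zeta\le2\lambda^2,$$
and the same holds for $U_{e,k}(1-\Pi)$. Thus $\|U_{e,k}-\Pi U_{e,k}\Pi\|\le3\lambda$.

The $K+1$ tuples $(\Pi U_{e,k}\Pi)_e$ lie in the unit ball of a real space of dimension at most $q/\lambda^2$, normed by the largest operator norm. By the volume bound, this ball contains at most $(3/\lambda)^{q/\lambda^2}$ points at pairwise distance greater than $\lambda$. So there are $k<k'$ with $\|U_{e,k'}-U_{e,k}\|\le7\lambda$ for all $e$. Using (5) once more,
$$\|U_{e,k'}U_{e,k}^*-M^{2r}\|\le8\lambda\qquad\text{for all }e. \tag{8}$$
Fix the nonempty set $I=[k']\setminus[k]$, and write $W_e=S_{e^I}$.

*Step 4: Rerouting each edge through the tree.* Consider the polynomial
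$$g_e(z)=\sum_{j=0}^{D_e-1}(1-z^\rho)^j,\qquad\text{so that}\qquad z^\rho g_e(z)=1-(1-z^\rho)^{D_e}.$$
Its degree is less than $\rho D$, its coefficients have absolute sum at most $2^{D_e}$, and $0\le g_e\le D_e$ on $[0,1]$. Also,
$$\sqrt z\,(1-z^\rho)^{D_e}\le\sqrt z\,\exp(-D_ez^\rho)\le D_e^{-1/(2\rho)}\qquad(0\le z\le1). \tag{9}$$

Define
$$\widetilde W_e:=S_{\alpha_e^I}M^{2r}g_e(M)S_{\beta_e^I},\qquad \widehat W_e:=S_{\alpha_e^\emptyset}M^{2r}g_e(M)S_{\beta_e^\emptyset}=M^\rho g_e(M)S_0.$$
The outer factors have kernels in $[0,1]$, and the middle factor has norm at most $D_e$. Hence the kernels of $\widetilde W_e$ and $\widehat W_e$ are bounded by $D_e$ in absolute value. By (9) and the singular value decomposition,
$$\|S_0-\widehat W_e\|\le D_e^{-1/(2\rho)}. \tag{10}$$

In $\widetilde W_e$, replace $M^{2r}$ by $U_{e,k'}U_{e,k}^*$, using (8). Then expand $g_e$ and apply (6) to each monomial. The result is $W_e(W_e^*W_e)^\rho g_e(W_e^*W_e)$, which is close to $W_e$ by (9). Adding the three errors gives
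$$\|W_e-\widetilde W_e\|\le8\lambda D_e+2^{D_e}\zeta+D_e^{-1/(2\rho)}. \tag{11}$$

*Step 5: Counting.* For a family of kernels $X=(X_e)_e$ on $A\times B$, let
$$\Lambda(X):=\mathbb E_{(a_x),(b_y)}\prod_{e=(x,y)\in E(F)}X_e(a_x,b_y).$$
Suppose that we replace one kernel $X_e$ by $X_e'$, where $e=(x,y)$. Fix all variables except $a_x$ and $b_y$. Since $F$ has no parallel edges, the product of the other kernels is a function of $a_x$ times a function of $b_y$. So $\Lambda$ changes by at most $\|X_e-X_e'\|$ times the product of the sup norms of the other kernels.

Replace the kernels in the order $e=1,\dots,q$. At step $e$, that product is at most $D_1\cdots D_{e-1}$. By (10), (11) and the choice of parameters,
$$|\Lambda(W)-\Lambda(\widetilde W)|\le\frac{3\tau}8,\qquad|\Lambda(S_0,\dots,S_0)-\Lambda(\widehat W)|\le\frac\tau8.$$

Expanding the polynomials expresses $\Lambda(\widetilde W)$ as a linear combination of the numbers $t(H_{\mathbf i},\phi_{\mathbf i}^I)$. The same combination of the numbers $t(H_{\mathbf i},\phi_{\mathbf i}^\emptyset)$ equals $\Lambda(\widehat W)$. By (7),
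$$|\Lambda(\widetilde W)-\Lambda(\widehat W)|\le2^{qD}\zeta\le\tau/8.$$

Finally, $F$ is a subgraph of the complete bipartite graph with $q$ vertices on each side. Two applications of Jensen's inequality give $\Lambda(S_0,\dots,S_0)\ge\delta_0^{q^2}\ge\tau$. Altogether, $\Lambda(W)\ge3\tau/8>0$.

Thus there are points $a_x,b_y$ with $W_e(a_x,b_y)=1$ for every edge $e=(x,y)$ of $F$. They define a homomorphism $F\to Q^n$ that maps all edges into $S$ and is the inclusion at every position $J_j$ with $j\in I$. This is a copy of $F$. ∎

**Remark 1.** Step 3 is the only reason for planting many coordinates. To see what it overcomes, give the edges of $Q$ integer labels, and let $S$ consist of the sequences whose label sum is divisible by $m$. Going around a cycle in one coordinate shifts this sum, and the shifts cancel when $m$ coordinates go around together. If $S$ fixes the sum as an integer, there is no such recurrence. The shift must then be canceled by other coordinates that wind in the opposite direction. The next section constructs graphs in which this is impossible.

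## V. Question Distributions without Exponential Decay

Let $\Gamma$ be a connected simple graph. Its *incidence graph* $Q(\Gamma)$ has the vertices of $\Gamma$ as Alice's questions and the edges of $\Gamma$ as Bob's. The question pairs are the $(v,e)$ with $v\in e$.

A *weight* is an integer function $w(u,v)$ on pairs of adjacent or equal vertices, with $w(u,v)=-w(v,u)$. In this section, a step of a walk may stay at its vertex, and $w(\gamma)$ denotes the total weight of a walk $\gamma$. A map $f:V(\Gamma)\to V(\Gamma)$ is *non-expansive* if it sends adjacent vertices to adjacent or equal vertices. It then sends each closed walk $\gamma$ to a closed walk $f\gamma$ of the same length.

**Definition 3.** A closed walk $\gamma$ is *irreversible* for $w$ if $w(\gamma)>0$ and $w(f\gamma)\ge0$ for every non-expansive $f$.

We use two constructions. In both, short cycles force any map with $w(f\gamma)<0$ to reflect $\gamma$, and three unevenly spaced chords rule out every reflection.

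**Example 1.** Let $\Gamma_0$ be the cycle $\mathbb Z_{24}$ with the chords (2). Set $w(u,u+1)=1$, and give the chords weight zero. Then $Q(\Gamma_0)$ has 54 edges. It is a subdivision of $K_{3,3}$, and so has treewidth three.

**Lemma 4.** The walk $\gamma=(0,1,\dots,23,0)$ in $\Gamma_0$ is irreversible.

*Proof.* The weight of each step is congruent to its displacement modulo 12. So every closed walk has weight in $12\mathbb Z$. A closed walk of length at most 12 has weight zero, since otherwise it would consist of 12 steps in one direction along the cycle and would not close.

Let $f$ be non-expansive. For $u\in\{0,3,7,12\}$, let $\theta_u$ be the closed walk $(u,u+1,\dots,u+12,u)$. For consecutive $u<u'$ in this set, consider the closed walk
$$(u,u+1,\dots,u',\ u'+12,u'+11,\dots,u+12,\ u).$$
As a signed sum of edges, it equals $\theta_u-\theta_{u'}$. Its length is $2(u'-u)+2\le12$, so its image under $f$ has weight zero. It follows that $w(f\theta_0)=w(f\theta_{12})$. Since $\gamma=\theta_0+\theta_{12}$ as a signed sum of edges,
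$$w(f\gamma)=2w(f\theta_0)\in24\mathbb Z.$$

If $w(f\gamma)<0$, then all 24 steps of $f\gamma$ have weight $-1$. Hence $f(u)=s-u$ for some $s$. This map must send chords to chords, so $s-\{0,3,7\}=\{0,3,7\}$ modulo 12. The only pair in this set with difference $\pm3$ is $\{0,3\}$, which forces $s\equiv3$. But $3-7\equiv8$ is not in the set. ∎

**Example 2.** For $h\ge4$, let $\Gamma_h$ have the vertices $(j,u)$ with level $0\le j\le h$ and $u\in\mathbb Z_{12}$. Its edges are:

- *ring edges* from $(j,u)$ to $(j,u+1)$, of weight $2^j$;
- *spokes* between $(j+1,u)$ and $(j,2u)$, of weight zero;
- *chords* between $(h,u)$ and $(h,u+6)$ for $u\in\{0,1,3\}$, of weight zero.

Then $Q(\Gamma_h)$ has $48h+30$ edges. Let $\gamma_j$ go once around the ring at level $j$ in the positive direction. The following lemma is proved in Appendix D.

**Lemma 5.** In $\Gamma_h$, the following hold.

1. Every closed walk of length five has $w$-weight zero.
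2. If a weight $z$ vanishes on all closed walks of length five, then $z(\gamma_h)=2^hz(\gamma_0)$.
3. The walk $\gamma_h$ is irreversible for $w$.

We can now state the main result.

**Theorem 2.**

1. Every distribution $P$ with question graph $Q(\Gamma_0)$ satisfies
$$\omega_P(n)\ge\frac1{4\sqrt n}\qquad\text{for all }n\ge1.$$
2. For $h\ge4$, every distribution $P$ with question graph $Q(\Gamma_h)$ satisfies
$$\omega_P(n)\ge\frac1{250}\,n^{-3/(h-2)}\qquad\text{for all }n\ge1.$$

*Proof.* Let $\Gamma$ be either graph, let $\gamma$ be its irreversible walk, and let $Q=Q(\Gamma)$. Orient each edge $e=\{u,v\}$ so that $w(u,v)\ge0$, and put $\ell(u,e)=0$ and $\ell(v,e)=w(u,v)$. Then
$$\ell(v',e)-\ell(u',e)=w(u',v')\qquad\text{for all }u',v'\in e. \tag{12}$$
For a sequence of $n$ question pairs, let $\Sigma$ be the sum of their labels $\ell$.

Suppose that $\phi=(\phi_1,\dots,\phi_n)$ is a copy of $Q$ in some set $S$. Let $f_j$ be the restriction of $\phi_j$ to Alice's side. For each edge $e=\{u,v\}$ of $\Gamma$, both $f_j(u)$ and $f_j(v)$ lie in the edge $\phi_j(e)$. Hence $f_j$ is non-expansive, and (12) gives
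$$z(u,v):=\Sigma\big(\phi(v),\phi(e)\big)-\Sigma\big(\phi(u),\phi(e)\big)=\sum_{j=1}^nw\big(f_j(u),f_j(v)\big). \tag{13}$$
One of the $f_j$ is the identity, so irreversibility implies
$$z(\gamma)=\sum_{j=1}^nw(f_j\gamma)>0. \tag{14}$$
By Lemma 1, it remains to find a set $S$ of large probability for which (14) is impossible.

*Part 1.* Here $\Sigma$ is binomial, with variance at most $n/4$. By Chebyshev's inequality, it lies within $\sqrt n$ of its mean with probability at least $3/4$. This range contains at most $3\sqrt n$ integers. So some level set $S$ of $\Sigma$ has $P^n(S)\ge1/(4\sqrt n)$. A copy of $Q$ in $S$ would have $z\equiv0$, contradicting (14).

*Part 2.* Let $N=2^{h-4}$ and $R=5N$, and let $m$ be the least integer with $R^m>2^hn$. Let $\mathcal D$ consist of the integers in $[0,R^m)$ whose base-$R$ digits are all less than $N$.

Since $0\le\Sigma<R^m$, each value of $\Sigma$ satisfies $\Sigma+\sigma\in\mathcal D$ for exactly $N^m$ integers $\sigma$, all with $|\sigma|<R^m$. By averaging, some set $S=\{\Sigma+\sigma\in\mathcal D\}$ has $P^n(S)\ge5^{-m}/2$. Moreover, $R\ge2^{h-2}$ and $R^2\ge2^h$, so $m\le3+\log_Rn$. Therefore
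$$P^n(S)\ge\tfrac1{250}\,n^{-\log5/\log R}\ge\tfrac1{250}\,n^{-3/(h-2)}.$$

Suppose that $S$ contains a copy of $Q$. By (13), each $z(u,v)$ is a difference of two elements of $\mathcal D$. Subtracting digit by digit gives
$$z=\sum_{i=0}^{m-1}R^iz_i,$$
where each $z_i$ is a weight with $|z_i(u,v)|<N$.

Let $\pi$ be a closed walk of length five. By (13) and Lemma 5(1), $z(\pi)=0$. Since $|z_i(\pi)|<5N=R$, every $z_i(\pi)$ vanishes: the first nonzero one would have to be divisible by $R$.

Lemma 5(2) now shows that $2^h$ divides $z_i(\gamma_h)$. But $|z_i(\gamma_h)|<12N<2^h$, so $z_i(\gamma_h)=0$ for every $i$. Hence $z(\gamma_h)=0$, contradicting (14). ∎

**Remark 2.** Part 1 shows that the treewidth condition in [6] is best possible. Part 2 shows that no single polynomial rate holds for all two-prover question distributions, even with a constant depending on the distribution.

## VI. Applications

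### A. Games of Small Value

The definition of $\omega_P(n)$ only requires $\operatorname{val}(G)<1$. Combining the two theorems shows that a much smaller initial value does not restore exponential decay.

**Corollary 1.** For all $\varepsilon,\nu>0$, there are a question distribution and a constant $C$ such that, for every $n$, some game with this distribution has
$$\operatorname{val}(G)\le\nu\qquad\text{and}\qquad\operatorname{val}(G^n)\ge n^{-\varepsilon}/C.$$

*Proof.* Take $P$ from Theorem 2(2) with $3/(h-2)\le\varepsilon$. By Theorem 1, there is $m$ with $\omega_P(m)\le\nu$. Let $G_*$ be the game constructed for $mn$ repetitions, and put $G=G_*^m$. Its question distribution $P^m$ does not depend on $n$. Its value is at most $\nu$, and $\operatorname{val}(G^n)\ge(mn)^{-\varepsilon}/250$. ∎

### B. The Answer Length in Raz's Theorem

**Corollary 2.** Let $P$ be uniform on the 54 edges of $Q(\Gamma_0)$. For every $m\ge2$, there is a game with question distribution $P$, value at most $53/54$ and answer length $s=\Theta(m)$, such that for all $n\ge m$,
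$$\operatorname{val}(G^n)\ge\exp\big(-O(n\log s/s)\big).$$

*Proof.* Take the game from Theorem 2(1) for $m$ repetitions. Its answer length is given by Lemma 1. Playing blocks of $m$ coordinates independently yields $\operatorname{val}(G^n)\ge(4\sqrt m)^{-\lceil n/m\rceil}$. ∎

Thus the factor $1/s$ in Raz's exponent is optimal up to a logarithm even when the questions have constant length.

### C. Fully Supported Distributions

Adding a floor on all of $\mathcal X\times\mathcal Y$ restores exponential decay. The next corollary shows that the floor can account for the entire exponent, even when the value of the game is bounded away from one independently of $c$.

**Corollary 3.** Let $\mathcal X,\mathcal Y$ be the sides of $Q(\Gamma_0)$, so that $|\mathcal X||\mathcal Y|=648$. There are constants $C,\kappa>0$ such that the following hold for $0<c\le1/1296$.

1. Every $P\in\mathcal P_c(\mathcal X\times\mathcal Y)$ has $\omega_P(n)\le C\exp(-\kappa cn)$.
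2. For some $P\in\mathcal P_c(\mathcal X\times\mathcal Y)$ and every $n$, there is a game with $\operatorname{val}(G)\le107/108$ and $\operatorname{val}(G^n)\ge\exp(-1296cn)/(4\sqrt n)$.

*Proof.* For the uniform distribution on $\mathcal X\times\mathcal Y$, it is known that $\omega(n)\le C\exp(-\kappa'n)$ for some $C,\kappa'>0$ [7], [8]; see also [6]. Under (1), the number $N$ of coordinates drawn from the floor is binomial with parameters $n$ and $648c$. Condition on the set of these coordinates and on all other questions. This leaves a strategy for $N$ repetitions under the uniform distribution. Therefore
$$\omega_P(n)\le C\,\mathbb E\exp(-\kappa'N)\le C\exp\big(-648c(1-e^{-\kappa'})n\big).$$

For the second claim, let $\bar P$ in (1) be uniform on the edges of $Q(\Gamma_0)$. Use the game of Theorem 2(1), and accept automatically on all other pairs. Every strategy loses on a pair of probability at least $d_c/54\ge1/108$. In the repeated game, all coordinates are drawn from $\bar P$ with probability $d_c^n\ge\exp(-1296cn)$. Given this event, the provers win with probability at least $1/(4\sqrt n)$. ∎

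## VII. Conclusions

A fixed two-prover question distribution does not guarantee exponential parallel repetition when the answers are unbounded. The failure begins at treewidth three, and the decay can be slower than any prescribed power of $n$. On the other hand, the contraction supplied by the density floor always gives decay at least as fast as a power of $1/\log n$.

These bounds do not determine the exact worst-case rate. We leave open whether every two-prover distribution satisfies $\omega_P(n)=O(n^{-\kappa})$ for some $\kappa=\kappa(P)>0$.

## Appendix A: Proof of Lemma 1

If $\operatorname{val}(G)<1$, some component $F$ admits no strategy that wins on all of its edges. Suppose that the winning set of a strategy for $G^n$ contains a copy $\phi$ of $F$, with $\phi_i$ the inclusion. On question $v$, let each prover apply the repeated strategy to $\phi(v)$ and return its $i$-th answer. This wins on every edge of $F$, a contradiction.

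For the second claim, on questions $(x,y)$, accept the answers $(i,\mathbf x)$ and $(i',\mathbf y)$ exactly when
$$i=i',\qquad\mathbf x_i=x,\qquad\mathbf y_i=y,\qquad(\mathbf x,\mathbf y)\in S.$$
Since $Q$ is connected, a perfect strategy would use the same index $i$ for all questions. Its answers would then form a copy of $Q$ in $S$. Hence $\operatorname{val}(G)<1$.

In $G^n$, provers who receive $\mathbf x$ and $\mathbf y$ can answer $(i,\mathbf x)$ and $(i,\mathbf y)$ in coordinate $i$. They win whenever $(\mathbf x,\mathbf y)\in S$. ∎

## Appendix B: Proof of Lemma 2

Let $g$ be a $[0,1]$-valued function of independent variables $\xi_1,\dots,\xi_m$. The functions $\mathbb E[g\mid\xi_j]-\mathbb Eg$ are projections of $g-\mathbb Eg$ onto mutually orthogonal subspaces. Therefore
$$\sum_{j=1}^m\operatorname{Var}\big(\mathbb E[g\mid\xi_j]\big)\le\operatorname{Var}(g)\le\frac14. \tag{15}$$

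*Part 1.* Let $\pi_k$ be the probability of $S$ when $\mathbf e_1,\dots,\mathbf e_k$ are planted at $J_1,\dots,J_k$ and all other positions are independent with law $P$. Then $\pi_0=P^n(S)$, and $\pi_K=\mathbb E\,\mathbb E_{a,b}S_{\mathbf e}(a,b)$ by (3).

Condition on $J_1,\dots,J_{k-1}$, and let $g$ be the indicator of $S$ as a function of the other $n-k+1$ positions. Since $P(\mathbf e_k)\ge c$,
$$c\,\big(\mathbb E[g\mid\xi_j=\mathbf e_k]-\mathbb Eg\big)^2\le\operatorname{Var}\big(\mathbb E[g\mid\xi_j]\big).$$
Averaging over $j$ and using (15) and the Cauchy–Schwarz inequality gives $|\pi_k-\pi_{k-1}|\le\eta$. Summing over $k$ proves the claim.

*Part 2.* Let $x$ be the common $k$-th coordinate of the $\mathbf x^u$. Put $y=\mathbf y_k$, $y'=\mathbf y'_k$ and $d=|E_x|$. Condition on all $J_l$ with $l\ne k$. Then $J_k$ is uniform on the remaining $m=n-K+1$ positions.

Draw independent random cells at all these $m$ positions. Draw $a_1,\dots,a_s$ independently from Alice's side of their product. For $b$ on Bob's side, let $g(b)$ indicate that, for every $u$, the set $S$ contains the sequence with $(\mathbf x^u_l,\mathbf y_l)$ at position $J_l$ for $l\ne k$, and $(a_u,b)$ elsewhere.

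If the cell at position $j$ is $E_x$, then $b_j$ is uniform on the $d$ neighbors of $x$. The difference
$$\Delta_j:=\mathbb E_b[g\mid b_j=y]-\mathbb E_b[g\mid b_j=y']$$
then satisfies $\Delta_j^2\le2d\operatorname{Var}(\mathbb E_b[g\mid b_j])$. By (15),
$$\sum_j\mathbf 1\{\text{the cell at }j\text{ is }E_x\}\,\Delta_j^2\le d/2.$$

Each of these events has probability $cd/2$. Conditionally on the event for $j$, the variable $\Delta_j$ has the law of $\Delta$ given $J_k=j$. Taking expectations yields $(cd/2)\,m\,\mathbb E\,\mathbb E_{a_1,\dots,a_s}\Delta^2\le d/2$, as required. ∎

## Appendix C: Proof of Lemma 3

Consider a tree with a distinguished edge. The *depth* of a vertex is its distance to that edge. The *parent* of a vertex of positive depth is its neighbor of smaller depth, and the two ends of the distinguished edge are each other's parents.

Suppose that a vertex $v$ of $H$ has an image of positive depth, and that all neighbors of $v$ map to the parent of this image. Sending $v$ to the parent of that parent is a move, and it lowers the sum of the depths.

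For Part 2, distinguish $e_0$. Unless all depths are zero, a vertex whose image has maximal depth admits such a move. The initial sum of depths is at most $|V(H)||E|$.

For Part 1, lift both walks to the universal covering tree, starting from the same vertex. Since the walks are homotopic, their lifts also end at the same vertex. Distinguish an edge at the start, and apply the moves above at interior vertices for as long as possible. This takes at most $L^2$ moves per walk.

In a terminal walk, a step that increases the depth is never followed by a step back. The walk therefore oscillates on the distinguished edge and then follows the unique path to its endpoint. It is determined by its length and endpoint, so the two terminal walks agree. Projecting the moves to $Q$ proves the claim. ∎

## Appendix D: Proof of Lemma 5

Fix $j\le h-1$. On the levels $i\ge j$, consider the map $(i,u)\mapsto2^{i-j}u\in\mathbb Z_{12}$. It is constant along spokes and chords. A ring step changes it by the weight of that step divided by $2^j$. Consequently,
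$$\text{every closed walk within the levels }i\ge j\text{ has weight in }12\cdot2^j\,\mathbb Z. \tag{16}$$

*Part 1.* Given a closed walk of length five, let $j$ be the smaller of $h-1$ and its lowest level. The walk takes zero, two or four steps along spokes. With zero or two, it stays within levels $j$ and $j+1$, so its absolute weight is at most $10\cdot2^j$. With four, it has only one other step, at level at most $j+2$, so its absolute weight is at most $4\cdot2^j$. By (16), the weight is zero.

*Part 2.* For $j<h$, consider the twelve closed walks
$$(j+1,u),\ (j+1,u+1),\ (j,2u+2),\ (j,2u+1),\ (j,2u),\ (j+1,u),\qquad u\in\mathbb Z_{12}.$$
In their signed sum the spokes cancel, leaving $\gamma_{j+1}-2\gamma_j$. Thus $z(\gamma_{j+1})=2z(\gamma_j)$.

*Part 3.* Let $f$ be non-expansive. By Part 1, the weight $z(u,v)=w(f(u),f(v))$ vanishes on closed walks of length five. Part 2 and (16) with $j=0$ give
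$$w(f\gamma_h)=2^hw(f\gamma_0)\in12\cdot2^h\,\mathbb Z.$$
If this number is negative, all twelve steps of $f\gamma_h$ have weight $-2^h$. Hence $f(h,u)=(h,s-u)$ for some $s$.

Chords must map to chords, so $s-\{0,1,3\}=\{0,1,3\}$ modulo 6. The only pair with difference $\pm1$ is $\{0,1\}$, which forces $s\equiv1$. But $1-3\equiv4$ is not in the set. ∎

## References

[1] L. Grosse, S. Saeidian, T. J. Oechtering, and M. Skoglund, "Contraction and statistical inference under privacy for uniformly bounded distributions," arXiv:2609.28297, 2026.

[2] R. Raz, "A parallel repetition theorem," *SIAM J. Comput.*, vol. 27, 1998.

[3] T. Holenstein, "Parallel repetition: Simplification and the no-signaling case," *Theory of Computing*, vol. 5, 2009.

[4] O. Verbitsky, "Towards the parallel repetition conjecture," *Theoret. Comput. Sci.*, vol. 157, 1996.

[5] U. Feige and O. Verbitsky, "Error reduction by parallel repetition—a negative result," *Combinatorica*, vol. 22, 2002.

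[6] J. Hązła, T. Holenstein, and A. Rao, "Forbidden subgraph bounds for parallel repetition and the density Hales–Jewett theorem," arXiv:1604.05757, 2016.

[7] J.-Y. Cai, A. Condon, and R. J. Lipton, "On games of incomplete information," *Theoret. Comput. Sci.*, vol. 103, 1992.

[8] D. Peleg, "On the maximum density of 0–1 matrices with no forbidden rectangles," *Discrete Math.*, vol. 140, 1995.

[9] D. H. J. Polymath, "A new proof of the density Hales–Jewett theorem," *Ann. of Math.*, vol. 175, 2012.

[10] A. Bhangale, S. Khot, Y. P. Liu, and D. Minzer, "On inverse theorems and combinatorial lines," in *Proc. FOCS*, 2025.

[11] K. Mittal, "Multiplayer parallel repetition is the same as high-dimensional extremal combinatorics," preprint, 2025.

[12] U. Feige and J. Kilian, "Two-prover protocols—low error at affordable rates," *SIAM J. Comput.*, vol. 30, 2000.

[13] A. Rao, "Parallel repetition in projection games and a concentration bound," *SIAM J. Comput.*, vol. 40, 2011.

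[14] A. Frieze and R. Kannan, "Quick approximation to matrices and applications," *Combinatorica*, vol. 19, 1999.

[15] H. Furstenberg, "Ergodic behavior of diagonal measures and a theorem of Szemerédi on arithmetic progressions," *J. Analyse Math.*, vol. 31, 1977.

[16] M. Wrochna, "Homomorphism reconfiguration via homotopy," *SIAM J. Discrete Math.*, vol. 34, 2020.

[17] I. Z. Ruzsa, "Solving a linear equation in a set of integers I," *Acta Arith.*, vol. 65, 1993.
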